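\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\e}{\mathrm e}
\newcommand{\De}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\Err}{\mathcal E_d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[A semicircle law for thick points]{A semicircle law for the topological dimension of thick points}
\author{Claude}
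\date{Autonomous unpublished manuscript}

\begin{abstract}
The $a$-thick points of a log-correlated Gaussian field on $\R^d$ have Hausdorff dimension $d-a^2/2$. We determine their topological dimension when $d$ is large. Up to an error of order $(d^2\log d)^{1/3}$, it is $d$ times the mass that the semicircle law on $[-\sqrt{2d},\sqrt{2d}]$ gives to $[a,\infty)$. The homotopy groups of the set vanish up to that degree, with the same error. In particular the $a$-thick points form a path-connected set for all $0\le a\le(1-o(1))\sqrt{2d}$, while there are none for $a>\sqrt{2d}$. We also find the leading order of the set-to-set distance exponent of the exponential metric with parameter $\xi$, whenever $\xi\sqrt d\to\infty$. The results hold for all the usual cut-offs.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a centered Gaussian field on $\R^d$, $d\ge2$, whose covariance behaves like $-\log|x-y|$ near the diagonal. Such a field is only a distribution. One studies it through a cut-off $X_\eps$, a continuous Gaussian process with variance asymptotic to $\log(1/\eps)$. The places where the field is exceptionally large are recorded by the sets of thick points
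\begin{equation}\label{eq:thick}
\begin{aligned}
T(a)&=\Big\{x\in\R^d:\lim_{\eps\to0}\frac{X_\eps(x)}{\log(1/\eps)}=a\Big\},\\
T_\ge(a)&=\Big\{x\in\R^d:\liminf_{\eps\to0}\frac{X_\eps(x)}{\log(1/\eps)}\ge a\Big\}.
\end{aligned}
\end{equation}
They carry the multiplicative chaos measures of \citet{Kah}, and their size is well understood. The set $T(a)$ has Hausdorff dimension $d-a^2/2$ for $0\le a<\sqrt{2d}$ and is empty for $a>\sqrt{2d}$. This was shown by \citet{HMP} for circle averages of the planar Gaussian free field (GFF), and by \citet{CH} for a large class of cut-offs in every dimension. The latter paper also gives a criterion for two cut-offs to have the same thick points (see \citet{Amb} for general mollifiers). The thick points are therefore attached to the field itself, and one can ask what kind of space they form.

Much less is known about this. In the plane, \citet{APP} proved that $T(a)$ is totally disconnected for every $a\neq0$. \citet{DGZ} found that high dimensions are different: for each fixed $a$, the set $T_\ge(a)$ contains an unbounded path once $d$ is large enough. They use a second moment method. The explicit bound they record, for branching random walk, allows a thickness of order $\sqrt{\log d}$, and they leave the statement for $T(a)$ open. Their interest comes in part from the metric obtained by weighting lengths with $\e^{\xi X}$ (\citet{DGZt}), for which paths of thick points of $-X$ are short cuts.

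In this article we describe the topology of thick points in high dimension, over the whole range of thicknesses. Theorem~\ref{thm:dim} states that the topological dimension of $T(x\sqrt{2d})$ is
\[
d\Big(\frac2\pi\int_x^1\sqrt{1-s^2}\,\De s+o(1)\Big),\qquad 0\le x\le1,
\]
whereas its Hausdorff dimension is $d(1-x^2)$. By Theorem~\ref{thm:approx}, every polyhedron of slightly smaller dimension can be moved into this set by an arbitrarily small deformation. It follows that thick points stay path-connected up to $(1-o(1))\sqrt{2d}$. To leading order, then, paths can be as thick as single points. Theorem~\ref{thm:metric} gives the corresponding sharp asymptotics for set-to-set distances in the exponential metric.

The semicircle law enters through the Hessian. If $X$ is regularized by the heat flow, the trace of the Hessian is tied to the derivative in the scale. The traceless part is a matrix from the Gaussian orthogonal ensemble (GOE) with its trace removed, and in the natural units its spectrum fills $[-\sqrt{2d},\sqrt{2d}]$. A point that moves along eigenvectors at the speed of the heat flow gains thickness at a rate equal to the eigenvalue. A $k$-dimensional surface needs about $k$ directions in order to move continuously, so it gains at the rate of the $k$th eigenvalue. Alexander duality and the symmetry $X\mapsto-X$ show that it cannot do better.

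Several of these ideas have been used before. Following extreme eigenvectors of the Hessian, with a spectral bound that holds at all points at once, is the method by which \citet{Sub} reaches ground states of spherical spin glasses. Similar steps appear in the games of \citet{BR}. The link between Hessians of isotropic fields and the GOE was exploited by \citet{Fyo}, and by \citet{BD} to relate the index of a critical point to its height. \citet{FS} found by the replica method that logarithmic correlations lie on the boundary of full replica symmetry breaking, which suggests that Subag's method should lose nothing here. Duality between complementary dimensions is a standard tool in homological percolation (\citet{DKS}). Our task is to move a whole surface through infinitely many scales, while controlling every one of its points.

The article is organized as follows. Section~\ref{sec:construction} defines the field and the cut-offs, and Subsection~\ref{subsec:main} states the results. In Section~\ref{sec:examples} we check our assumptions for the standard cut-offs. Section~\ref{sec:proof} contains the proofs.

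\section{Construction of the field and its approximations}\label{sec:construction}

\subsection{The log-correlated field}
Let $\omega_d$ be the area of the unit sphere of $\R^d$ and let $\mu(\De\zeta)=\omega_d^{-1}|\zeta|^{-d}\De\zeta$. In polar coordinates, $\mu$ is the product of $\De\rho/\rho$ and the uniform probability on the sphere. Let $W$ be a complex white noise with control measure $\mu$, so that $\int f\,\De W$ is a real centered Gaussian variable of variance $\int|f|^2\De\mu$ whenever $f(-\zeta)=\overline{f(\zeta)}$. For a Schwartz function $\phi$ put $\widehat\phi(\zeta)=\int\e^{i\zeta\cdot x}\phi(x)\De x$ and
\[
(X,\phi)=\int\big(\widehat\phi(\zeta)-\widehat\phi(0)\one_{|\zeta|\le1}\big)W(\De\zeta).
\]
On test functions of mean zero, $X$ has covariance kernel $-\log|x-y|$ (see \citet{DRSV}). The indicator only fixes the additive constant.

\subsection{The cut-offs}
\subsubsection{Heat cut-off}
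For $t\ge0$ let $\tau=\tau(t)=\e^{-2t}/d$ and
\begin{equation}\label{eq:u}
u(t,x)=\int\big(\e^{i\zeta\cdot x-\tau|\zeta|^2/2}-\one_{|\zeta|\le1}\big)W(\De\zeta).
\end{equation}
This is the convolution of $X$ with the Gaussian density of covariance $\tau I$, which lives at distance about $\e^{-t}$ from the origin. The function $u$ is smooth, and the heat equation reads
\begin{equation}\label{eq:heat}
\partial_tu=-d^{-1}\e^{-2t}\Delta u.
\end{equation}

\subsubsection{Admissible cut-offs}
We call a continuous centered Gaussian process $\{X_\eps(x):0<\eps\le1,\,x\in\R^d\}$ an \emph{admissible cut-off} if it can be realized, jointly Gaussian with $u$, so that the following hold.
\begin{enumerate}
\item[(A)] There are $\alpha,C'>0$ such that $\E[(X_\eps(x)-X_\eta(y))^2]\le C'r^\alpha$ whenever
\[
r:=\frac{|x-y|+|\eps-\eta|}{\eps\wedge\eta}\le1.
\]
\item[(B)] As $\eps\to0$, uniformly for $x$ in bounded sets,
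\[
\E\big[(X_\eps(x)-u(\log(1/\eps),x))^2\big]=o(\log(1/\eps)).
\]
\end{enumerate}
These conditions are modeled on those of \citet{CH}.

\subsection{Main results}\label{subsec:main}
Fix an admissible cut-off and define the thick points by \eqref{eq:thick}.

Notation: $\dim$ is the topological (covering) dimension, with $\dim\emptyset=-1$. We write $\sigma$ for the semicircle law, of density $\frac2\pi\sqrt{1-s^2}$ on $[-1,1]$, and set
\[
N_d(a)=d\,\sigma\big([a/\sqrt{2d},\infty)\big),\qquad \Err=(d^2\log d)^{1/3}.
\]
A constant is \emph{universal} if it depends on nothing, in particular not on $d$.

\begin{theorem}\label{thm:dim}
There is a universal constant $C_0$ such that, for every $d\ge2$, almost surely
\begin{align*}
|\dim T(a)-N_d(a)|&\le C_0\Err\quad\text{for all }a\ge0,\\
|\dim T_\ge(a)-N_d(a)|&\le C_0\Err\quad\text{for all }a\in\R.
\end{align*}
\end{theorem}

For instance $T(0)$, which has full Lebesgue measure, has topological dimension $(1/2+o(1))d$. The sets $T(a)$ with $a<0$ are covered by symmetry.

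The upper and the lower bound both come from the next theorem. By a \emph{$k$-domain} we mean a locally compact subset of a finite union of affine subspaces of dimension at most $k$, in some Euclidean space. Open subsets of $\R^k$ and compact $k$-dimensional polyhedra are examples. We say that $T\subseteq\R^d$ is \emph{$k$-dense} if, for every $k$-domain $P$ and all continuous $f\colon P\to\R^d$ and $\eta\colon P\to(0,\infty)$, there is a continuous $\widetilde f\colon P\to T$ with $|\widetilde f-f|\le\eta$.

\begin{theorem}\label{thm:approx}
There is a universal constant $C_1$ such that, for every $d\ge2$, the following holds almost surely. For all $a\in\R$ and all integers $k$ with
\[
0\le k\le N_d(a)-C_1\Err,
\]
the set $T_\ge(a)$ is $k$-dense. If moreover $a\ge0$, then $T(a)$ is $k$-dense.
\end{theorem}

To prove this we group the scales into windows. Within a window the map follows eigenvectors of the Hessian. This fails only near points where the spectrum is atypical on average over the window. Such points lie in small disjoint balls, and we push the map out of these balls before the window starts. Choosing between the top and the bottom of the spectrum lets us steer the thickness to exactly $a$.

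\begin{corollary}\label{cor:paths}
There is a universal constant $C$ such that, for every $d\ge2$, the following hold almost surely.
\begin{enumerate}
\item[(i)] For all $a$ with
\[
0\le a\le\sqrt{2d}\,\Big(1-C\Big(\frac{\log d}{d}\Big)^{2/9}\Big),
\]
the set $T(a)$ contains an unbounded path, and $T(a)\cap U$ is path-connected for every connected open $U\subseteq\R^d$.
\item[(ii)] For all $a\ge0$ and $1\le j\le N_d(a)-C_1\Err-1$, the homotopy group $\pi_j(T(a))$ is trivial.
\end{enumerate}
\end{corollary}

Our last result concerns the exponential metric. For $\xi>0$ and compact sets $K_1,K_2$ let
\[
D^\xi_\eps(K_1,K_2)=\inf_f\int_0^1\e^{\xi X_\eps(f(z))}|f'(z)|\,\De z,
\]
where $f$ ranges over piecewise $C^1$ paths from $K_1$ to $K_2$.

\begin{theorem}\label{thm:metric}
For every $\delta\in(0,1)$ there are $L$ and $d_0$ such that the following holds almost surely when $d\ge d_0$. For all $\xi\ge L/\sqrt d$ and all disjoint compact sets $K_1,K_2$ with non-empty interior,
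\begin{align*}
1+(1-\delta)\xi\sqrt{2d}&\le\liminf_{\eps\to0}\frac{\log D^\xi_\eps(K_1,K_2)}{\log\eps}\\
&\le\limsup_{\eps\to0}\frac{\log D^\xi_\eps(K_1,K_2)}{\log\eps}\le\xi\sqrt{2d}.
\end{align*}
The last inequality holds for all $\xi>0$.
\end{theorem}

\citet{DGZ} define the set-to-set exponent $\widetilde Q(\xi)$ by requiring the median of this distance to be $\eps^{1-\xi\widetilde Q+o(1)}$. They show that, if it exists, it tends to $-\infty$ as $d\to\infty$, provided $\xi$ does not tend to $0$ too fast (see \citet{CZ} for other bounds on distance exponents). With the same proviso on existence, Theorem~\ref{thm:metric} gives
\[
\widetilde Q(\xi)=-(1+o(1))\sqrt{2d}\qquad\text{as }d\to\infty\text{ and }\xi\sqrt d\to\infty.
\]
It also gives $\widetilde Q(\xi)>0$ for $\xi<1/\sqrt{2d}$. So the phase $\widetilde Q<0$ begins at $\xi$ of order exactly $d^{-1/2}$. In the proof the directions of motion are chosen at random, so that the length of the path grows slowly on average. Improving a path scale by scale is an idea used in the plane by \citet{DG}.

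\begin{remark}
These are results about large $d$. For small $d$ the error term makes them empty, and we do not claim that the order of $\Err$ is optimal.
\end{remark}

\section{Examples}\label{sec:examples}
In this section implicit constants may depend on $d$, on the cut-off and, in the verification of (B), on a bound for $|x|$. We take $\tau=\eps^2/d$.

\subsection{White-noise and mollifier cut-offs for the massive GFF}\label{subsec:ex1}
The massive field of \citet{CH}, normalized to have logarithmic variance, has spectral measure $b^2\mu$, where $b(\zeta)=|\zeta|^{d/2}(\mathfrak m^2+|\zeta|^2)^{-d/4}$ and $\mathfrak m>0$. Consider
\[
X_\eps(x)=\int\e^{i\zeta\cdot x}\varrho(\eps\zeta)b(\zeta)W(\De\zeta).
\]
Here $\varrho$ is either the indicator of the unit ball, or the Fourier transform of a probability measure with a first moment and with $\varrho(\zeta)=O(|\zeta|^{-\beta})$ for some $\beta>0$. The second case includes smooth compactly supported mollifiers and sphere averages.
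\begin{enumerate}
\item[(A)] Let $\eps\le\eta$. In the second case
\[
|\e^{i\zeta\cdot x}\varrho(\eps\zeta)-\e^{i\zeta\cdot y}\varrho(\eta\zeta)|=O\big(r\eps|\zeta|\wedge(\eps|\zeta|)^{-\beta}\big),
\]
so the variance of the increment is $O(r^{2\beta/(1+\beta)})$. For the indicator it is at most $r^2+\log(\eta/\eps)\le2r$.
\item[(B)] The integrand of $X_\eps(x)-u(\log(1/\eps),x)$ is $O(|\zeta|)$ for $|\zeta|\le1$. It is $O(|\zeta|^{-2}+\eps|\zeta|)$ for $1<|\zeta|\le1/\eps$, and beyond that it is bounded by a negative power of $\eps|\zeta|$. The variance is therefore bounded.
\end{enumerate}
The same computations apply to mollifications of $X$ itself. In particular $u(\log(1/\eps),x)$ satisfies (A).

\subsection{Integral cut-offs}
Let $\nu$ be a rotation invariant probability measure on $\R^d$ with $\int(|\zeta|^\alpha+|\zeta|^{-\alpha})\De\nu<\infty$ for some $\alpha\in(0,1]$. Suppose that
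\[
\E[X_\eps(x)X_\eta(y)]=\int_{\eps\vee\eta}^1\widehat\nu\Big(\frac{x-y}{s}\Big)\frac{\De s}{s}.
\]
This covers the integral cut-off of the massive GFF in \cite{CH} and the space-time white noise fields of \cite{DGZt,DGZ}.
\begin{enumerate}
\item[(A)] Since $1-\widehat\nu(z)=O(|z|^\alpha)$, the variance of the increment is at most $|\log(\eta/\eps)|+O(r^\alpha)$.
\item[(B)] Let $\nu_s$ be the image of $\nu$ under $\zeta\mapsto\zeta/s$, and let $W'$ be a white noise on $\R^d\times(0,\infty)$ with control measure $\nu_s(\De\zeta)\De s/s$. As $\int_0^\infty\nu_s\,\De s/s=\mu$, we may take $W=W'(\,\cdot\times(0,\infty))$ and $X_\eps(x)=\int_{\eps<s<1}\e^{i\zeta\cdot x}\De W'$. Write $\Phi(\rho)=\nu(B(0,\rho))$ and let $\psi$ be the integrand in \eqref{eq:u}. The variance in (B) equals
\begin{align*}
&\int|\e^{i\zeta\cdot x}-\psi|^2\big(\Phi(|\zeta|)-\Phi(\eps|\zeta|)\big)\De\mu\\
&\qquad+\int|\psi|^2\big(1-\Phi(|\zeta|)+\Phi(\eps|\zeta|)\big)\De\mu.
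\end{align*}
We have $\Phi(\rho)=O(\rho^\alpha)$ and $1-\Phi(\rho)=O(\rho^{-\alpha})$. Splitting at $|\zeta|=1$ and $|\zeta|=1/\eps$ shows that both integrals are bounded.
\end{enumerate}

\section{Proof of the main results}\label{sec:proof}
From now on $C$ is a universal constant and $C_d$ is a constant depending only on $d$. Both may change at each occurrence. The symbols $O(\cdot)$ and $o(\cdot)$ refer to limits with $d$ fixed. We assume that $d$ exceeds a large universal constant, since for bounded $d$ Theorems~\ref{thm:dim} and~\ref{thm:approx} become trivial when $C_0$ and $C_1$ are large. For matrices, $|\cdot|$ and $\la\cdot,\cdot\ra$ are the Hilbert--Schmidt norm and scalar product. The eigenvalues of a symmetric matrix form the vector $\lambda=(\lambda_1\ge\dots\ge\lambda_d)$. Note that $N_d$ is $\sqrt d$-Lipschitz and that $N_d(a)+N_d(-a)=d$.

We use two standard Gaussian tools (see \citet{Ver}). The first is concentration: a $1$-Lipschitz function of independent standard Gaussians has variance at most $1$, and exceeds its mean by $r$ with probability at most $\e^{-r^2/2}$. The second is Dudley's entropy bound for processes with sub-Gaussian increments.

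\subsection{Reduction to the heat cut-off}
For an integer $n\ge1$ we put $\ell=\ell(n)=\lceil n^{2/3}\rceil$. This will be the length of the window of scales that starts at $n$.

\begin{lemma}\label{lem:modulus}
Almost surely the following hold.
\begin{enumerate}
\item[(i)] $X_\eps(x)-u(\log(1/\eps),x)=o(\log(1/\eps))$, uniformly on bounded sets.
\item[(ii)] For all large $n$, whenever $|x|\le n$, $|y-x|\le2n^2\e^{-n}$ and $t\in[n,n+\ell]$,
\[
|u(n,y)-u(n,x)|\le n^{3/5},\qquad|u(t,y)-u(n,x)|\le n^{9/10}.
\]
\item[(iii)] $|u(t,x)|\le(\sqrt{2d}+o(1))t$, uniformly on bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider for each $n$ a continuous centered Gaussian process with variance at most $v_n$. Suppose that its index set is a union of $\e^{O(n)}$ cells, on each of which the expected oscillation is $O(1)$. By concentration on each cell and the Borel--Cantelli lemma, the supremum of its absolute value is almost surely $O(1+\sqrt{nv_n})$. In each case below, the bound on the oscillation follows from (A) and Dudley's bound.

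For (i), take $t=\log(1/\eps)\in[n,n+1]$ and cells of spatial diameter $\e^{-n}$. By (B) we have $v_n=o(n)$.

For (ii), the index is $(t,x,y)$, and the cells have length $1$ in $t$ and diameter $\e^{-n-\ell}$ in $x$ and $y$. From \eqref{eq:u},
\begin{align*}
\Var(u(n,y)-u(n,x))&\le\int_0^\infty(4\wedge\rho^2|x-y|^2)\e^{-\tau(n)\rho^2}\frac{\De\rho}\rho\le C_d\log n,\\
\Var(u(t,y)-u(n,y))&\le\int_0^\infty\big(\e^{-\tau(t)\rho^2/2}-\e^{-\tau(n)\rho^2/2}\big)\frac{\De\rho}\rho=t-n.
\end{align*}
So the two suprema are $O(\sqrt{n\log n})$ and $O(n^{5/6})$.

For (iii), there are $O(\e^{dn})$ cells with $t\in[n,n+1]$, and $v_n=n+O(1)$. The same union bound then gives the constant $\sqrt{2d}$.
\end{proof}

By (i) it is enough to prove Theorems~\ref{thm:dim} and~\ref{thm:approx} for $X_\eps=u(\log(1/\eps),\cdot)$.

\subsection{Estimates on the Hessian}
For a unit vector $\theta$ define the following functions of $(t,x)$:
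\[
g=\e^{-t}\nabla u,\qquad M=\e^{-2t}\Big(\nabla^2u-\frac{\Delta u}{d}I\Big),\qquad M_\theta=\e^{-t}\partial_\theta M.
\]
The heat equation \eqref{eq:heat} gives the identity on which the proofs rest:
\begin{equation}\label{eq:key}
\e^{-2t}\nabla^2u+(\partial_tu)I=M.
\end{equation}

We collect all the derivatives we need in one Gaussian vector. Let $\mathcal H_j$ be the space of real homogeneous polynomials of degree $j$ on $\R^d$, with the $L^2$ norm of the uniform probability on the sphere. Let $\mathcal H$ be the orthogonal direct sum of $\mathcal H_1,\dots,\mathcal H_4$, a space of dimension at most $4d^4$. Define $J(t,x)\in\mathcal H$ by
\[
\la J(t,x),p\ra=\tau^{j/2}p(\nabla)u(t,x),\qquad p\in\mathcal H_j.
\]

\begin{lemma}\label{lem:cov}
The law of $J(t,x)$ does not depend on $(t,x)$. The cross-covariance operator of $J(t,x)$ and $J(t',x')$ has norm at most $C\e^{-|t-t'|}$. If $t,t'\ge n$ and $|x-x'|\ge\e^{-n}$, its norm is also at most $C_d(\e^n|x-x'|)^{-2}$. Finally, for $|t-t'|\le1$,
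\begin{equation}\label{eq:incr}
\E|J(t,x)-J(t',x')|^2\le Cd^5\big(|t-t'|+\e^t|x-x'|\big)^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $p\in\mathcal H_j$ and $p'\in\mathcal H_{j'}$ have norm one, and let $\tau'=\tau(t')$. The covariance of $\la J(t,x),p\ra$ and $\la J(t',x'),p'\ra$ is
\[
\tau^{j/2}\tau'^{j'/2}\int i^{j-j'}p(\zeta)p'(\zeta)\e^{i\zeta\cdot(x-x')}\e^{-(\tau+\tau')|\zeta|^2/2}\mu(\De\zeta).
\]
The first assertion follows by scaling. By Cauchy--Schwarz on the sphere, the absolute value is at most $C\tau^{j/2}\tau'^{j'/2}(\tau+\tau')^{-(j+j')/2}$. This is at most $C\e^{-|t-t'|}$ because $j,j'\ge1$.

Up to sign, the integral is $(pp')(\nabla)$ applied, at $x-x'$, to the convolution of $\log|\cdot|$ with a Gaussian density. For $1\le l\le8$, the derivatives of order $l$ of such a convolution at $z$ are bounded by $C_d|z|^{-l}$, whatever the variance. Indeed, by scaling we may take variance one. The logarithm is the sum of a compactly supported integrable function and a smooth function whose derivatives of order $l$ are $O((1+|z|)^{-l})$, and the bound holds for both parts. Since $j+j'\ge2$, the spatial decay follows.

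For \eqref{eq:incr}, the integrand of $\la J(t,x),p\ra$ against $W$ is
\[
i^jp(\zeta/|\zeta|)\,\psi(\sqrt\tau|\zeta|)\,\e^{i\zeta\cdot x},\qquad\psi(\rho)=\rho^j\e^{-\rho^2/2}.
\]
In $L^2(\mu)$, its derivative in $t$ has norm at most $C$, and its derivative in a unit spatial direction has norm at most $C\tau^{-1/2}=C\sqrt d\,\e^t$. Now sum over an orthonormal basis of $\mathcal H$.
\end{proof}

Let $Z$ be a standard Gaussian vector in $\R^d$. For $p\in\mathcal H_j$ we have
\[
\e^{-jt}p(\nabla)u=\la J,d^{j/2}p\ra,\qquad|d^{j/2}p|^2\le\E|Z|^{2j}\,|p|^2=\E[p(Z)^2].
\]
Let $A^\circ$ be the traceless part of a symmetric matrix $A$. Then $\E[(Z\cdot A^\circ Z)^2]=2|A^\circ|^2$ and $\E[(Z\cdot A^\circ Z)^4]\le C|A^\circ|^4$. Taking $p(\zeta)=\theta\cdot\zeta$, $\zeta\cdot A^\circ\zeta$ and $(\theta\cdot\zeta)(\zeta\cdot A^\circ\zeta)$, we find that
\begin{equation}\label{eq:linear}
g,\ M\text{ and }M_\theta\text{ are images of }J\text{ under linear maps of norm at most }C.
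\end{equation}
Taking for $p$ a product of linear forms, and then using \eqref{eq:heat}, we get for unit vectors $\theta_1,\dots,\theta_j$ and $1\le j\le4$
\begin{equation}\label{eq:derivs}
\e^{-jt}|\partial_{\theta_1}\cdots\partial_{\theta_j}u|+|\partial_tu|+\e^{-t}|\nabla\partial_tu|+|\partial_t^2u|\le C|J|.
\end{equation}

Let $\gamma_i=\E[\lambda_i(M)]$ and $\gamma=(\gamma_1,\dots,\gamma_d)$. By symmetry $\gamma_i=-\gamma_{d+1-i}$.

\begin{lemma}\label{lem:count}
For all $a\in\R$ we have $\#\{i:\gamma_i\ge a\}\ge N_d(a)-Cd^{2/3}$.
\end{lemma}

\begin{proof}
Since $\E|Z|^4=d(d+2)$,
\[
\Var\la M,A\ra=d^2\,\frac{2|A^\circ|^2}{d(d+2)}\,\tau^2\int_0^\infty\rho^3\e^{-\tau\rho^2}\De\rho=\frac d{d+2}|A^\circ|^2.
\]
Hence $M$ has the law of $\kappa G^\circ$, where $\kappa^2=d/(2d+4)$ and $G$ is a GOE matrix with off-diagonal variance $1$. In particular $\gamma_i=\kappa\E[\lambda_i(G)]$.

The expected spectral distribution of $G/(2\sqrt d)$ is within Kolmogorov distance $Cd^{-1/2}$ of $\sigma$ (\citet[Theorem 8.2]{BS}). The ratio of $2\kappa\sqrt d$ to $\sqrt{2d}$ is within $C/d$ of $1$. Therefore, for $r>0$,
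\[
\E\,\#\{i:\kappa\lambda_i(G)\ge a+r\}\ge N_d(a)-r\sqrt d-C\sqrt d.
\]
By concentration $\Var(\kappa\lambda_i(G))\le1$. So Chebyshev's inequality bounds the left side by $\#\{i:\gamma_i\ge a\}+d/r^2$. Take $r=d^{1/6}$.
\end{proof}

Let $\Lambda=\max_{|\theta|=1}|M_\theta|$. We measure how atypical the field is at $(t,x)$ by
\[
F=|\lambda(M)-\gamma|+|g|+d^{-2}|J|+(\Lambda-\E\Lambda)_+.
\]
By \eqref{eq:linear} and the Hoffman--Wielandt inequality $|\lambda(A)-\lambda(B)|\le|A-B|$, the variable $F$ is a $C$-Lipschitz function of $J$. The covariance operator of $J$ has norm at most $C$. So $\Lambda$, each $\lambda_i(M)$ and each coordinate of $g$ and of $J$ have variance at most $C$. This gives
\begin{equation}\label{eq:meanF}
\E F\le C\sqrt d.
\end{equation}
Similarly $\E|M_\theta|\le Cd$. As $\Lambda$ is at most twice the maximum over a $1/2$-net of the sphere with at most $5^d$ points, concentration yields $\E\Lambda\le Cd$. Thus
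\begin{equation}\label{eq:third}
|M_\theta|\le Cd+F.
\end{equation}
Put $R=d^4$. For integers $l\ge0$ define
\[
F_l(x)=\sup\{F(t,y):t\in[l,l+1],\ |y-x|\le R\e^{-l}\}.
\]
Let $\widetilde F_l(x)$ be the same supremum with $2R$ in place of $R$. Then $F_l(x)\le\widetilde F_l(x')$ whenever $|x-x'|\le\e^{-l}$.

\begin{lemma}\label{lem:conc}
There is a universal constant $C_2$ with the following property. Let $\mathcal I$ be a finite non-empty set of integers in $[n,\infty)$, and let $x_1,\dots,x_q\in\R^d$. Suppose either that $q=1$ and $n\ge0$, or that $n\ge C_d$, $q\le\sqrt n$ and the points are at mutual distance at least $n\e^{-n}$. Then
\[
\Prob\Big(\sum_{i=1}^q\sum_{l\in\mathcal I}\widetilde F_l(x_i)^2>C_2\,q|\mathcal I|\,d\log d\Big)\le\e^{-3dq|\mathcal I|}.
\]
\end{lemma}

\begin{proof}
On the block that defines $\widetilde F_l(x)$, the process $F$ has constant mean. By concentration and \eqref{eq:incr}, its increments have sub-Gaussian norm at most $C$ times the metric
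\[
1\wedge d^3\big(|t-t'|+\e^l|y-y'|\big).
\]
For $r<1$ the block is covered by $(Cd^7/r)^{d+1}$ balls of radius $r$ in this metric. Dudley's bound and \eqref{eq:meanF} give $\E\widetilde F_l(x)\le C\sqrt{d\log d}$. A supremum of $C$-Lipschitz functions is $C$-Lipschitz, so $\Var\widetilde F_l(x)\le C$. If $Y^2$ denotes the double sum, it follows that $\E Y\le C\sqrt{q|\mathcal I|d\log d}$.

Now choose one point $z_{i,l}$ in each block. By Lemma~\ref{lem:cov}, the cross-covariance of $J(z_{i,l})$ and $J(z_{i',l'})$ has norm at most $C\e^{-|l-l'|}$. If $i\ne i'$, the spatial distance between the two points is at least $(n-4R)\e^{-n}\ge n\e^{-n}/2$. The norm is then also at most $C_dn^{-2}$, and hence at most $C_dn^{-1}\e^{-|l-l'|/2}$. Summing over $(i',l')$, we see that the covariance operator of the vector $(J(z_{i,l}))_{i,l}$ has norm at most $C$, provided $q=1$ or $C_dq/n\le1$.

The Euclidean norm of $(F(z_{i,l}))_{i,l}$ is therefore a $C$-Lipschitz function of the standard Gaussians that generate $W$. So is $Y$, which is its supremum over the choice of the points. Concentration concludes the proof.
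\end{proof}

We call a point $x$ \emph{$n$-bad} if $|x|\le2n$ and
\[
\sum_{l=n}^{n+\ell-1}F_l(x)^2>C_2\,\ell\,d\log d.
\]

\begin{lemma}\label{lem:bad}
Almost surely the following hold for all large $n$.
\begin{enumerate}
\item[(i)] $\sum_{l=0}^{n-1}F_l(x)^2\le C_2\,n\,d\log d$ whenever $|x|\le n$.
\item[(ii)] There are finitely many disjoint closed balls, of diameter at most $n^2\e^{-n}/2$, whose interiors cover all points at distance less than $n\e^{-n}$ from an $n$-bad point.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{lem:conc} with $q=1$ at the points of an $\e^{-n}$-net of $B(0,n)$. There are at most $\e^{2dn}$ of them, so the Borel--Cantelli lemma applies.

For (ii), let $q=\lceil n^{1/3}\rceil$, so that $q\ell\ge n$. We first show that, for large $n$, there are no $q$ points that are $n$-bad and have all their mutual distances in $[2n\e^{-n},n^2\e^{-n}]$. Given such points, move each to the nearest point of a fixed maximal $\e^{-n-\ell}$-separated subset of $B(0,2n)$. The new points have mutual distances in $[n\e^{-n},2n^2\e^{-n}]$, and they realize the event of Lemma~\ref{lem:conc} with $\mathcal I=\{n,\dots,n+\ell-1\}$. The number of possible $q$-tuples is at most
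\[
\e^{dn}(5n^2\e^\ell)^{dq}\le\e^{5dq\ell/2}.
\]
The total probability is thus at most $\e^{-dn/2}$, which is summable.

Take a maximal $2n\e^{-n}$-separated set of $n$-bad points, and the closed balls of radius $3n\e^{-n}$ around them. Their interiors cover the required set. As long as two balls meet, replace them by one ball that contains both and whose radius is the sum of their radii. Suppose that this creates a ball made of at least $q$ original ones. The first such ball is made of fewer than $2q$, so its diameter is at most $12qn\e^{-n}\le n^2\e^{-n}$. This contradicts the previous paragraph. Hence the procedure ends with disjoint balls of diameter at most $6qn\e^{-n}\le n^2\e^{-n}/2$.
\end{proof}

From now on we fix a realization for which the conclusions of Lemmas~\ref{lem:modulus} and~\ref{lem:bad} hold. No further randomness of the field is used.

\subsection{Proof of Theorem~\ref{thm:approx} and Corollary~\ref{cor:paths}}
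Set $h=d^{-6}$. We begin with two claims. The first describes how $u$ changes along a walk that moves at the speed of the heat flow.

\begin{claim}\label{claim:walk}
Let $n<n'$ be non-negative integers, $t_j=n+jh$ and $1\le b\le d/2$. Suppose that
\begin{equation}\label{eq:walk}
y_{j+1}=y_j+\sqrt{2h}\,\e^{-t_j}v_j,\qquad|v_j|\le b,
\end{equation}
for $0\le j<(n'-n)/h$, and let $x$ be the last point of the walk. Then $|y_j-x|\le R\e^{-t_j}$ for all $j$. Moreover, with $l=\lfloor t_j\rfloor$, we have $F(t_j,y_j)\le F_l(x)$ and
\begin{equation}\label{eq:taylor}
\begin{aligned}
u(t_{j+1},y_{j+1})-u(t_j,y_j)={}&\sqrt{2h}\,g\cdot v_j+h\,v_j\cdot Mv_j\\
&+h(1-|v_j|^2)\partial_tu+\mathcal R_j.
\end{aligned}
\end{equation}
Here $g$, $M$ and $\partial_tu$ are evaluated at $(t_j,y_j)$, and $|\mathcal R_j|\le Cb^3hF_l(x)/d$.
\end{claim}

\begin{proof}
We have $|y_j-x|\le b\sqrt{2h}\,\e^{-t_j}/(1-\e^{-h})\le2bd^3\e^{-t_j}\le R\e^{-t_j}$. Since $1/h$ is an integer, $[t_j,t_{j+1}]\times[y_j,y_{j+1}]$ lies in the block that defines $F_l(x)$. On this block $|J|\le d^2F_l(x)$.

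Expand $u$ to first order in $t$ and to second order in space, and substitute \eqref{eq:key}. This gives the main terms of \eqref{eq:taylor}. By \eqref{eq:derivs} the remainder is at most $C(h^2+bh^{3/2}+b^3h^{3/2})d^2F_l(x)$, and $\sqrt h\,d^2=1/d$.
\end{proof}

The second claim chooses the directions continuously. It is here that the dimension of the domain selects an eigenvalue.

\begin{claim}\label{claim:direction}
Let $P$ be a $k$-domain with $k<d$, and let $A$ be a locally Lipschitz map from $P$ to the symmetric $d\times d$ matrices. There is a locally Lipschitz $v\colon P\to\R^d$ with $|v|=1$ and $v\cdot Av\ge\lambda_{k+1}(A)-1$ everywhere.
\end{claim}

\begin{proof}
Let $B$ be the positive part of the matrix $A-(\lambda_{k+1}(A)-1)I$. It is locally Lipschitz on $P$ and has at least $k+1$ eigenvalues in $[1,\infty)$. Every unit vector in its range satisfies the required inequality. So it is enough to find one $w\in\R^d$ with $B(z)w\ne0$ for all $z\in P$, and to set $v=Bw/|Bw|$.

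Let $K\subseteq P$ be compact and let $c$ be a Lipschitz constant of $B$ on $K$. Cover $K$ by $O(r^{-k})$ balls of radius $r$ with centers $z_i\in K$. If $|w|\le1$ and $B(z)w=0$ for some $z\in K$, then $|B(z_i)w|\le cr$ for some $i$. For each $i$, this confines $w$ to a subset of the unit ball of volume $O(r^{k+1})$. Letting $r\to0$, we see that these $w$ form a null set. As $P$ is $\sigma$-compact, almost every $w$ in the unit ball will do.
\end{proof}

Let $m=\lceil\Err\rceil$. For $0\le k\le d-m-1$ put
\[
\beta_k=\gamma_{k+m+1}-3-2\sqrt{C_2\,d\log d/m}.
\]
The next lemma carries a map across one window.

\begin{lemma}\label{lem:window}
The following holds for all large $n$. Let $P$ be a $k$-domain with $k\le d-m-1$, and let $f\colon P\to\R^d$ and $s\colon P\to[-1,1]$ be locally Lipschitz. There is a locally Lipschitz $f^*\colon P\to\R^d$ such that $|f^*-f|\le n^2\e^{-n}$ and
\[
s(z)\big(u(n+\ell,f^*(z))-u(n,f(z))\big)\ge\beta_k\,\ell
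\]
for every $z\in P$ with $|f(z)|\le n$ and $|s(z)|=1$.
\end{lemma}

\begin{proof}
{\bf Step 1 (leaving the bad balls).} Since $k<d$, the set $f(P)$ has measure zero. In the interior of each ball of Lemma~\ref{lem:bad}(ii) choose a point outside $f(P)$, and project the ball radially from that point onto its boundary. Extended by the identity, these projections form a map that is locally Lipschitz away from the chosen points. Its composition with $f$ is a locally Lipschitz map $y_0\colon P\to\R^d$. We have $|y_0-f|\le n^2\e^{-n}/2$, and $y_0(P)$ is at distance at least $n\e^{-n}$ from every $n$-bad point.

{\bf Step 2 (the walk).} Given $y_j\colon P\to\R^d$, apply Claim~\ref{claim:direction} to
\[
A=sM-h^{-2}gg^{\mathsf T},
\]
where $M$ and $g$ are evaluated at $(t_j,y_j(z))$. Call the resulting unit field $v_j$, and define $y_{j+1}$ by \eqref{eq:walk}. Let $f^*=y_{\ell/h}$. All these maps are locally Lipschitz, and $|f^*-y_0|\le R\e^{-n}$ by Claim~\ref{claim:walk}. For $n>R$ it follows that $|f^*-f|\le n^2\e^{-n}$ and that no point of $f^*(P)$ is $n$-bad.

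{\bf Step 3 (the gain).} Fix $z$ with $|f(z)|\le n$ and $s=s(z)=\pm1$, and let $x=f^*(z)$. We have $|\sqrt{2h}\,g\cdot v_j|\le h^{-1}(g\cdot v_j)^2+h^2/2$. Interlacing under a rank one perturbation gives $\lambda_{k+1}(A)\ge\lambda_{k+2}(sM)$. Hence
\[
s\big(\sqrt{2h}\,g\cdot v_j+h\,v_j\cdot Mv_j\big)\ge h\,v_j\cdot Av_j-h^2/2\ge h\big(\lambda_{k+2}(sM)-2\big).
\]
By the symmetry of $\gamma$ we have $|\lambda(sM)-\gamma|=|\lambda(M)-\gamma|\le F$. For each of the $m$ indices $k+2\le i\le k+m+1$,
\[
\gamma_i-\lambda_i(sM)\ge\gamma_{k+m+1}-\lambda_{k+2}(sM).
\]
Therefore $\lambda_{k+2}(sM)\ge\gamma_{k+m+1}-F/\sqrt m$. Now use \eqref{eq:taylor} with $|v_j|=b=1$. As $C/d\le1/\sqrt m$, we obtain
\[
s\big(u(t_{j+1},y_{j+1})-u(t_j,y_j)\big)\ge h\Big(\gamma_{k+m+1}-2-\frac{2F_{\lfloor t_j\rfloor}(x)}{\sqrt m}\Big).
\]
The point $x$ satisfies $|x|\le2n$ and is not $n$-bad. So Cauchy--Schwarz gives $\sum_{l=n}^{n+\ell-1}F_l(x)\le\ell\sqrt{C_2d\log d}$. Summing over $j$, we get
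\[
s\big(u(n+\ell,x)-u(n,y_0(z))\big)\ge(\beta_k+1)\ell.
\]
Finally $|u(n,y_0(z))-u(n,f(z))|\le n^{3/5}\le\ell$ by Lemma~\ref{lem:modulus}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Since $d\sqrt{\log d/m}\le\Err$, Lemma~\ref{lem:count} and the Lipschitz bound on $N_d$ give
\[
\#\big\{i:\gamma_i\ge a+3+2\sqrt{C_2d\log d/m}\big\}\ge N_d(a)-C\Err.
\]
For a large universal $C_1$, the assumption on $k$ makes the right side at least $k+m+1$. Then $k\le d-m-1$ and $a\le\beta_k$.

Let $P$, $f$ and $\eta$ be as in the definition of $k$-density. Using a partition of unity, choose locally Lipschitz $f_0$ and $\eta_0$ with $|f_0-f|\le\eta/2$ and $0<\eta_0\le\eta/2$. Fix a large $n_0$ and let
\[
n_{i+1}=n_i+\ell(n_i),\qquad r_i=\sum_{j\ge i}n_j^2\e^{-n_j}\le2n_i^2\e^{-n_i}.
\]
The function $\chi_i=1\wedge(\eta_0/r_i-1)_+$ is locally Lipschitz and vanishes where $\eta_0\le r_i$. At each point it equals $1$ for large $i$. Given $f_i$, put
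\[
H_i(z)=u(n_i,f_i(z))-an_i.
\]
If the target is $T_\ge(a)$, let $s_i=1$. If it is $T(a)$, let $s_i=\max(-1,\min(1,-H_i))$. Apply Lemma~\ref{lem:window} to $n_i$, $f_i$ and $s_i$, and set
\[
f_{i+1}=f_i+\chi_i(f_i^*-f_i).
\]
The maps $f_i$ converge uniformly to a continuous map $\widetilde f$, and $|\widetilde f-f_i|\le r_i$. Taking the first $i$ with $\chi_i(z)>0$, we see that $|\widetilde f(z)-f_0(z)|\le\eta_0(z)$. So $|\widetilde f-f|\le\eta$.

Fix $z\in P$ and write $H_i=H_i(z)$. For large $i$ we have $\chi_i(z)=1$ and $|f_i(z)|\le n_i$. By Lemma~\ref{lem:modulus}(ii), $H_{i+1}-H_i=O(n_i^{9/10})$ and
\begin{equation}\label{eq:between}
u(t,\widetilde f(z))-at=H_i+O(n_i^{9/10}),\qquad n_i\le t\le n_{i+1}.
\end{equation}
In the first case, Lemma~\ref{lem:window} and $a\le\beta_k$ show that $H_i$ is eventually non-decreasing. Hence $\widetilde f(z)\in T_\ge(a)$ by \eqref{eq:between}.

In the second case $0\le a\le\beta_k$. For large $i$, Lemma~\ref{lem:window} gives $H_{i+1}\ge H_i$ if $H_i\le-1$, and $H_{i+1}\le H_i$ if $H_i\ge1$. In all cases
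\[
|H_{i+1}|\le\max\big(|H_i|,\,1+|H_{i+1}-H_i|\big).
\]
It follows that $H_i=O(n_i^{9/10})$. Hence $\widetilde f(z)\in T(a)$ by \eqref{eq:between}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:paths}]
For $0\le x\le1$ we have $N_d((1-x)\sqrt{2d})\ge dx^{3/2}/C$. So $T(a)$ is $1$-dense in the range of (i). Approximating a straight line gives an unbounded path. Next let $f\colon[0,1]\to U$ be a path between two points of $T(a)\cap U$. Approximate it on $P=(0,1)$ with $\eta(z)=cz(1-z)$, where $c>0$ is small. The result extends continuously to a path in $T(a)\cap U$ with the same end points.

For (ii), extend a map from the $j$-sphere into $T(a)$ to a map from the closed unit ball of $\R^{j+1}$ into $\R^d$. Then approximate it on the open ball with $\eta(z)=1-|z|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dim}}
We use the following classical facts. Here $\check H$ denotes \v Cech cohomology.
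\begin{enumerate}
\item[(T1)] For separable metric spaces, dimension does not increase on passing to a subspace. A countable union of closed sets of dimension at most $k$ has dimension at most $k$ (\citet[Chapter 1]{Eng}).
\item[(T2)] In a separable metric space of dimension less than $k$, any $k$ pairs of disjoint closed sets can be separated by $k$ closed sets with empty common intersection. This is impossible for the $k$ pairs of opposite faces of $[-1,1]^k$ (\citet[Sections 1.7 and 1.8]{Eng}).
\item[(T3)] (Alexandroff) A compact metric space $K$ of finite dimension $k\ge0$ has a closed subset $B$ with $\check H^k(K,B;\Z)\ne0$ (\citet[Section 1]{Dra}).
\item[(T4)] (Alexander duality) For compact sets $B\subseteq K\subseteq\R^d$,
\[
\check H^{d-i}(K,B;\Z)\cong H_i(\R^d\setminus B,\R^d\setminus K;\Z)
\]
(\citet[Theorem 6.2.17]{Spa}).
\end{enumerate}
The next claim is a standard consequence of them. We include the proof.

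\begin{claim}\label{claim:top}
Let $T\subseteq\R^d$ be $k$-dense, with $0\le k<d$. Then $\dim T\ge k$, and every compact set $K\subseteq\R^d\setminus T$ has $\dim K\le d-k-1$.
\end{claim}

\begin{proof}
The set $T$ is non-empty, which settles the first assertion for $k=0$. For $k\ge1$, let $f\colon[-1,1]^k\to T$ be continuous and within $1/2$ of the inclusion of the cube in $\R^d$. The images of opposite faces are disjoint compact sets. If $\dim T<k$, they can be separated in $T$ by closed sets with empty common intersection. The preimages of these sets contradict (T2).

For the second assertion let $B\subseteq K$ be closed, and put $U=\R^d\setminus B$ and $V=\R^d\setminus K$. Let $i\le k$. As $U$ and $V$ are open, every class in $H_i(U,V;\Z)$ is represented by a finite chain of affine simplices. Let $P\subseteq U$ be the support of this chain and $P'\subseteq V$ the support of its boundary. Then $P$ is a compact $k$-domain, so there is a continuous $f\colon P\to T\subseteq V$ as close to the inclusion as we wish. When it is close enough, the straight line homotopy between the two is a homotopy of maps of pairs $(P,P')\to(U,V)$. Since $f(P)\subseteq V$, the class is zero.

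By (T4), $\check H^j(K,B;\Z)=0$ for $d-k\le j\le d$ and every closed $B\subseteq K$. As $\dim K\le d$, (T3) gives $\dim K\le d-k-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Theorem~\ref{thm:approx} and Claim~\ref{claim:top} show that both dimensions are at least $N_d(a)-C_1\Err-1$. Since $T(a)\subseteq T_\ge(a)$, it remains to bound $\dim T_\ge(a)$ from above. This set is contained in the union of the compact sets
\[
K_n=\{x:|x|\le n,\ u(t,x)\ge(a-1)t\text{ for all }t\ge n\}.
\]
Each $K_n$ is disjoint from
\[
T^-=\Big\{x:\liminf_{t\to\infty}\frac{-u(t,x)}t\ge2-a\Big\}.
\]
Let $k=\lfloor N_d(2-a)-C_1\Err\rfloor$. The field $-u$ has the law of $u$, so $T^-$ is $k$-dense if $k\ge0$, almost surely for all $a$ at once. Claim~\ref{claim:top} gives
\[
\dim K_n\le d-k-1\le N_d(a-2)+C_1\Err\le N_d(a)+2\sqrt d+C_1\Err.
\]
If $k<0$ this holds trivially. We conclude by (T1).
\end{proof}

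\subsection{Proof of Theorem~\ref{thm:metric}}
\begin{proof}
Every path from $K_1$ to $K_2$ has length bounded below inside a fixed bounded neighborhood of $K_1$. So the last inequality of the theorem follows from Lemma~\ref{lem:modulus}(i) and (iii).

For the first one let $\beta=(1-\delta)\sqrt{2d}$. By symmetry we may replace $u$ by $-u$. By Lemma~\ref{lem:modulus}(i) and (ii), it is then enough to find for each large integer $N$ a path $f$ from $K_1$ to $K_2$, inside a fixed bounded set, with
\begin{equation}\label{eq:goal}
\int_0^1\e^{-\xi u(N,f(z))}|f'(z)|\,\De z\le\e^{-(1+\xi\beta+o(1))N}.
\end{equation}
We first treat $\xi_0=L/\sqrt d$. Below, $C_\delta$ depends only on $\delta$.

{\bf Step 1 (a smooth spectral weight).} Let $c=1-\delta/3$. Choose a smooth $\varphi\colon\R\to[1,\infty)$, equal to $1$ outside a compact set, such that $\psi(s)=(s-c)\varphi(s)^2$ satisfies $\int\psi\,\De\sigma>0$. It suffices to make $\varphi$ large on a subinterval of $(c,1)$. Let $b=\max\varphi$, assume $d\ge2b$, and define the matrix
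\[
\Pi=\frac{\varphi(M/\sqrt{2d})}{|\varphi(M/\sqrt{2d})|}.
\]
It is a smooth function of $(t,x)$ with $\Tr\Pi^2=1$. The denominator is at least $\sqrt d$, so the operator norm of $\Pi$ is at most $b/\sqrt d$. The map $A\mapsto\varphi(A)$ is Lipschitz for the Hilbert--Schmidt norm, with constant $\max|\varphi'|$. Hence by \eqref{eq:third}, for every unit vector $\theta$,
\begin{equation}\label{eq:dPi}
|\e^{-t}\partial_\theta\Pi|\le C_\delta|M_\theta|/d\le C_\delta(1+F/d).
\end{equation}

By Lemma~\ref{lem:count} and the symmetry of $\gamma$, the empirical measure of the numbers $\gamma_i/\sqrt{2d}$ tends to $\sigma$ as $d\to\infty$. Its second moment is bounded, since $|\gamma|^2\le\E|M|^2\le Cd^2$. As $\psi$ is Lipschitz, $\sum_i\psi(\gamma_i/\sqrt{2d})\ge0$ for large $d$. Thus $\sum_i\psi(\lambda_i(M)/\sqrt{2d})\ge-C_\delta F$, and
\begin{equation}\label{eq:trace}
\Tr(M\Pi^2)-c\sqrt{2d}=\sqrt{2d}\,\frac{\sum_i\psi(\lambda_i(M)/\sqrt{2d})}{\sum_i\varphi(\lambda_i(M)/\sqrt{2d})^2}\ge-\frac{C_\delta F}{\sqrt d}.
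\end{equation}

{\bf Step 2 (a random deformation).} Let $f_0\colon[0,1]\to\R^d$ be a straight segment from an interior point of $K_1$ to an interior point of $K_2$. Fix $n$ so large that the closed balls of radius $R\e^{-n}$ around its end points lie in $K_1$ and $K_2$. Let $t_j=n+jh$, and let $w_0,w_1,\dots$ be independent and uniform on $\{-1,1\}^d$. Define
\[
f_{j+1}=f_j+\sqrt{2h}\,\e^{-t_j}v_j,\qquad v_j(z)=\Pi(t_j,f_j(z))w_j.
\]
Since $|v_j|\le b$, Claim~\ref{claim:walk} applies. In particular every $f_j$ is a smooth path from $K_1$ to $K_2$ within distance $R\e^{-n}$ of $f_0$.

Fix $z$, and evaluate $g$, $M$, $\Pi$, $\partial_tu$ and $F$ at $(t_j,f_j(z))$. Let $\E_j$ be the average over $w_j$ alone, and put
\[
V_j=\sqrt{2h}\,(\Pi g)\cdot w_j+h\Big(v_j\cdot Mv_j-\Tr(M\Pi^2)+(1-|v_j|^2)\partial_tu\Big).
\]
Both terms are centered, because $\E_j[v_jv_j^{\mathsf T}]=\Pi^2$. We have $|\Pi g|\le bF/\sqrt d$, and the second term is at most $C_\delta hd^2F$ in absolute value by \eqref{eq:linear} and \eqref{eq:derivs}. Note that $hd^4\le1/d$. Cauchy--Schwarz and Hoeffding's lemma give
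\[
\E_j\big[\e^{-2\xi_0V_j}\big]\le\exp\big(C_\delta\xi_0^2hF^2/d\big).
\]
Write $f_j'(z)=|f_j'(z)|\theta$ with $|\theta|=1$. Then
\[
f_{j+1}'(z)=|f_j'(z)|\big(\theta+\sqrt{2h}\,(\e^{-t_j}\partial_\theta\Pi)w_j\big),
\]
so \eqref{eq:dPi} yields
\[
\E_j|f_{j+1}'(z)|^2\le|f_j'(z)|^2\exp\big(C_\delta h(1+F^2/d^2)\big).
\]
By Cauchy--Schwarz again,
\[
\E_j\big[\e^{-\xi_0V_j}|f'_{j+1}(z)|\big]\le\e^{h\rho_j}|f_j'(z)|,\qquad\rho_j:=C_\delta\Big(1+(1+L^2)\frac{F^2}{d^2}\Big).
\]
Here $\rho_j$ depends only on $w_0,\dots,w_{j-1}$. Therefore
\[
S_j(z)=|f_j'(z)|\exp\Big(-\sum_{i<j}(\xi_0V_i+h\rho_i)\Big)
\]
is a supermartingale. Let $j^*=(N-n)/h$. By Fubini's theorem there is a choice of the $w_j$ with $\int_0^1S_{j^*}(z)\De z\le|f_0'|$. We fix such a choice and let $f=f_{j^*}$.

{\bf Step 3 (the weighted length).} Let $x=f(z)$. By Claim~\ref{claim:walk}, the value of $F$ at step $i$ is at most $F_{\lfloor t_i\rfloor}(x)$. For large $N$, Lemma~\ref{lem:bad}(i) gives
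\[
\sum_{l<N}F_l(x)^2\le C_2Nd\log d,\qquad\sum_{l<N}F_l(x)\le N\sqrt{C_2d\log d}.
\]
Together with \eqref{eq:taylor} and \eqref{eq:trace}, this shows that, uniformly in $z$,
\begin{align*}
\sum_{i<j^*}h\rho_i&\le C_\delta N\Big(1+(1+L^2)\frac{\log d}d\Big),\\
u(N,x)&\ge\sum_{i<j^*}V_i+\big(c\sqrt{2d}-C_\delta\sqrt{\log d}\big)N-O(1).
\end{align*}
So the integral in \eqref{eq:goal} with $\xi=\xi_0$ is at most $\e^{-\vartheta N+O(1)}$, where
\[
\vartheta=c\sqrt2\,L-C_\delta\Big(1+L\sqrt{\frac{\log d}d}+(1+L^2)\frac{\log d}d\Big).
\]
Choose $L$ so that $\delta\sqrt2L/3\ge2C_\delta+1$. Then choose $d_0$ so that the last bracket is at most $2$ for $d\ge d_0$. We get
\[
\vartheta\ge1+(1-2\delta/3)\sqrt2L>1+\xi_0\beta,
\]
which proves \eqref{eq:goal} for $\xi_0$.

{\bf Step 4 (larger $\xi$).} Let $x$ be a point of the path. The path has length at least $\e^{-N}$ inside $B(x,\e^{-N})$, and on this ball $u(N,\cdot)\le u(N,x)+N^{3/5}$ by Lemma~\ref{lem:modulus}(ii). So \eqref{eq:goal} for $\xi_0$ forces $u(N,x)\ge(\beta-o(1))N$, uniformly along the path. For $\xi\ge\xi_0$, the integrand in \eqref{eq:goal} is therefore at most $\e^{-(\xi-\xi_0)(\beta-o(1))N}$ times the integrand for $\xi_0$. This gives \eqref{eq:goal} for $\xi$ and completes the proof.
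\end{proof}

\end{document}
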